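\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Bilinear estimates and GWP for the Boltzmann equation]{Bilinear Estimates for Hard Sphere Collisions and Global Well-Posedness for the Boltzmann Equation in One Space Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a pointwise estimate for the gain term of the hard sphere collision operator, with a constant that is optimal up to the endpoint. It shows that, apart from a term which the loss term absorbs, the gain term has null structure with respect to transport in a fixed direction. We combine this with the bilinear estimate for transversal waves on $\RR^{1+1}$. As a result, the hard sphere Boltzmann equation with one space variable and three velocity variables is globally well-posed for arbitrarily large bounded data decaying like $|v|^{-k}$, $k>6$. The collision kernel is not truncated. In the periodic case the solution is bounded uniformly in time, preserves smoothness, and converges exponentially to a Maxwellian.
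\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about upper bounds for the gain term of the hard sphere collision operator,
$$ Q^+(f,g)(v)=\int_{\RR^3}\int_{S^2}|v-v_*|\,f(v')g(v_*')\,d\sigma\, dv_*,\qquad v',v_*'=\frac{v+v_*}{2}\pm\frac{|v-v_*|}{2}\sigma .$$
Here $d\sigma$ is the uniform probability measure on $S^2$, so $Q^+$ is symmetric in $f$ and $g$. In the Boltzmann equation the gain term competes with the loss term $fLf$, where
$$ Lf(v)=\int_{\RR^3}|v-v_*|f(v_*)\,dv_*. $$
We work in the space $L^\infty_k$ with norm $\|f\|_k=\|\jb{v}^kf\|_{L^\infty}$, where $\jb{v}=(1+|v|^2)^{1/2}$.

An inequality $\jb{v}^kQ^+(f,f)\le\kappa\|f\|_kLf$ with $\kappa<1$ would bound every solution in $L^\infty_k$. No such inequality can hold, because Maxwellians satisfy $Q^+(f,f)=fLf$. We therefore look for a remainder term which is harmless in one space dimension. On $\RR^{1+1}$, a product of two waves with different speeds is much better behaved than a product of parallel waves. The sharp $X^{s,b}$ form of this principle is due to Candy \cite{Candy}. Since a particle with velocity $v$ moves with speed $v_1$, the natural remainder is the null form
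$$ \Lambda_\epsilon f(v)=\int_{\jb{v_*}\ge\epsilon\jb{v}}|v_1-v_{*1}|\,f(v_*)\,dv_*,\qquad 0\le\epsilon<1. $$
We write $\Lambda=\Lambda_0$. Our first result is that this remainder suffices.

\begin{theorem}\label{thm:gain}
Let $k>4$ and
\begin{equation}\label{eq:kappa}
\kappa>\frac{4}{k-2}.
\end{equation}
For every sufficiently small $\epsilon>0$ there is a constant $C_0$ such that, for all $0\le f\in L^\infty_k(\RR^3)$ and $v\in\RR^3$,
\begin{equation}\label{eq:gain}
\jb{v}^kQ^+(f,f)(v)\le\|f\|_k\big(\kappa Lf(v)+C_0\Lambda_\epsilon f(v)\big).
\end{equation}
If $\kappa<\frac4{k-2}$, then \eqref{eq:gain} fails for every $\epsilon>0$ and every $C_0$.
\end{theorem}

\begin{remark}
We can take $\kappa<1$ when $k>6$. This threshold comes from collisions between a fast and a slow particle, and is familiar from the work of Carleman \cite{Carleman}; see also \cite{Ark83,GMM}. The point of Theorem \ref{thm:gain} is that the remainder contains $|v_1-v_{*1}|$ rather than $|v-v_*|$.
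\end{remark}

Applying \eqref{eq:gain} to $\jb{v}^{-k}$ recovers the standard bound
\begin{equation}\label{eq:crude}
\|Q^+(f,g)\|_{k-1}+\|fLg\|_{k-1}\lesssim\|f\|_k\|g\|_k .
\end{equation}
For the application we need a version of \eqref{eq:gain} in which $\|f\|_k$ multiplies the null form of only a small part of $f$. Given $K\ge2$, set
$$ f_{low}=\min\{f,K\}\ind_{|v|\le K},\qquad f_{hi}=f-f_{low}. $$

\begin{corollary}\label{cor:gain}
Let $k,\kappa,\epsilon,C_0$ be as in Theorem \ref{thm:gain}. For $K\ge2$ and $\mu>0$ there is a constant $C_{K,\mu}$ such that, for all $0\le f\in L^\infty_k(\RR^3)$,
$$ \jb{v}^kQ^+(f,f)\le\|f\|_k\big(\kappa Lf+C_0\Lambda_\epsilon f_{hi}+\mu\big)+C_{K,\mu}\ind_{\epsilon\jb{v}\le\jb{K}}\,\Lambda f. $$
\end{corollary}

Our second result concerns the Boltzmann equation for a hard sphere gas whose state depends on a single space variable,
\begin{equation}\label{eq:B}
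\p_tf+v_1\p_xf=Q(f,f),\qquad f(0)=f_0\ge0,
\end{equation}
where
$$ Q(f,g)=Q^+(f,g)-\tfrac12\big(fLg+gLf\big). $$
Here $v\in\RR^3$, and $x$ lies in $\TT=\RR/\mathbb{Z}$ or in $\RR$. Other periods, and other Knudsen numbers, reduce to this case by scaling.

Two features of \eqref{eq:B} matter for us. The first is that mass, momentum and energy are conserved, while the entropy $\iint f\log f$ decreases. These are the only general a priori bounds, and they give no pointwise control of $f$. The second is that the equation is invariant under dilations of $x$ and, independently, of $v$, and both scalings preserve the mass. The problem is thus critical in two ways: one has to exclude concentration in space, and also the formation of cold regions in which relative velocities are small.

Global strong solutions of the Boltzmann equation are known for spatially homogeneous data \cite{Carleman,Ark72} and in several perturbative regimes. These include data near a Maxwellian \cite{Ukai,GMM}, near vacuum \cite{IS}, and near a homogeneous solution \cite{AEP,GMM}, as well as certain large amplitude data with small relative entropy \cite{DHWY}. For general data one has the renormalised solutions of DiPerna and Lions \cite{DL}, whose construction gives neither uniqueness nor regularity. The rates of convergence to equilibrium obtained by Desvillettes and Villani \cite{DV} are conditional on uniform bounds for the solution.

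More is known in one space dimension. For discrete velocity models, large bounded solutions were constructed by Crandall and Tartar \cite{Tartar}, Beale \cite{Beale} and Bony \cite{Bony}. With a continuum of velocities, colliding particles can have almost the same speed $v_1$, and the transversality behind these results degenerates. Arkeryd \cite{Ark88} obtained large solutions under restrictions on the kernel. Cercignani \cite{Cer95,Cer05} adapted Bony's functional to construct weak solutions which need no renormalisation.

The strongest large data results that we know of are those of Biryuk, Craig and Panferov \cite{BCP} and of Wynter \cite{Wynter}. They give global strong solutions with bounded density, and \cite{Wynter} gives exponential bounds on its growth. Both require the kernel to be cut off at small relative velocities, and so exclude hard spheres. We prove global well-posedness for the hard sphere kernel itself.

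By a \emph{solution} on a compact time interval $I$ we mean a nonnegative $f\in C(I;L^1)\cap L^\infty(I;L^\infty_k)$ which satisfies \eqref{eq:B} in the sense of distributions. When $x\in\RR$ we also require $(1+x^2+|v|^2)f\in L^\infty(I;L^1)$. We write $\|f\|_{L^1_j}=\|\jb{v}^jf\|_{L^1}$.

\begin{theorem}\label{thm:torus}
Let $k>6$, and let $0\le f_0\in L^\infty_k(\TT\times\RR^3)$ have mass $M>0$. Then \eqref{eq:B} has a unique global solution $f$, and the following hold.
\begin{enumerate}
\item[(i)] We have $\sup_{t\ge0}\|f(t)\|_k\le C(k,M,\|f_0\|_k)$. Any two such solutions satisfy $\|f(t)-g(t)\|_{L^1_2}\le e^{Ct}\|f_0-g_0\|_{L^1_2}$, where $C$ depends only on $k$ and on their bounds in $L^\infty_k$.
\item[(ii)] Let $\cM(v)$ be the Maxwellian with the mass, momentum and energy of $f_0$. For $0\le j<k$ there are $C,c>0$, depending on $f_0$ and $j$, such that $\|f(t)-\cM\|_j\le Ce^{-ct}$.
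\item[(iii)] If $f_0$ and all its derivatives lie in $L^\infty_j$ for every $j$, then the same is true of $f$ on bounded time intervals. If $f_0$ is bounded by a Gaussian, then $f$ is bounded by a Gaussian on each bounded time interval.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:line}
Let $k>6$ and $0\le f_0\in L^\infty_k(\RR\times\RR^3)$, with $(1+x^2+|v|^2)f_0\in L^1$. Then \eqref{eq:B} has a unique global solution.
\end{theorem}

\begin{remark}
The data may contain vacuum. By uniqueness, the symmetry $(x,v_1)\mapsto(-x,-v_1)$ is preserved, so Theorem \ref{thm:torus} includes a gas between two specularly reflecting plates. We do not treat diffusely reflecting walls, or data of infinite mass on $\RR$. The method also does not cover the kernels $|v-v_*|^\gamma$ with $\gamma<1$; see Proposition \ref{prop:counter}.
\end{remark}

The plan of the proof resembles the one used for the Dirac--Klein--Gordon system in \cite{Candy}, which builds on work of Selberg and Tesfahun. There a bilinear estimate for transversal waves yields an almost conservation law, and a field which has no conservation law of its own is then controlled by an induction over short time steps. We need the $L^1$ form of the transversality estimate, which in kinetic theory is due to Tartar and Bony, rather than the $X^{s,b}$ form.

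Together with the entropy dissipation, this estimate bounds $Q(f,f)$ in $L^1_{t,x,v}$, so that $f$ is almost conserved along free trajectories. It follows that the integral of $\Lambda_\epsilon f_{hi}$ along \emph{every} free trajectory is small over a suitable time step. Corollary \ref{cor:gain} then controls $\|f\|_k$ over that step, and the number of steps is bounded a priori. The use of entropy to make a large solution locally small is an idea of Crandall and Tartar. Comparing gain and loss terms through the entropy dissipation is standard; see \cite{DL}. Apart from textbook facts, the only outside result we use is the perturbative theorem of \cite{GMM}, which turns convergence to equilibrium into exponential convergence.

The article is arranged as follows. Section \ref{sec:linear} contains the estimates for the transport equation. Theorems \ref{thm:torus} and \ref{thm:line} are proved in Section \ref{sec:gwp}. The estimates for $Q^+$ are proved in Section \ref{sec:bilinear}, which does not depend on the two sections before it. Section \ref{sec:counter} gives the counter examples.

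\medskip
\textbf{Notation}: We write $a\lesssim b$ for $a\le Cb$. Norms are taken in $(x,v)$, or in $v$ alone for functions of $v$. The operators $Q^+$, $L$ and $\Lambda_\epsilon$ act in $v$ only. As usual $f_*=f(v_*)$, $f'=f(v')$ and $f'_*=f(v'_*)$. We set $w=v-v_*$, and note that $|w|\le\jb{v}\jb{v_*}$. The measure $|w|\,d\sigma\,dv\,dv_*$ is invariant under the exchange of primed and unprimed velocities.

We let $\cT=\p_t+v_1\p_x$ and $g^\sharp(t,x,v)=g(t,x+tv_1,v)$. If $g$ and $\cT g$ are locally integrable, then $g^\sharp$ is absolutely continuous in $t$ for almost every $(x,v)$, with derivative $(\cT g)^\sharp$. This justifies the chain and product rules used below.

\section{Linear Estimates}\label{sec:linear}

In this section $x$ lies in $\TT$ or $\RR$, $k>6$, and $I=[s,t]$. We call $g\ge0$ \emph{admissible} if
$$ g\in C(I;L^1)\cap L^\infty(I;L^1_1\cap L^\infty_k),\qquad \cT g\in L^1(I;L^1). $$
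Define the local average
$$ \bar g(\tau,x,v)=\int_{|y|<\frac12}g(\tau,x-y,v)\,dy, $$
which on $\TT$ is the spatial mean. For $g\ge0$ and $0<\epsilon<1$ we have
\begin{equation}\label{eq:mean}
\Lambda\bar g\le\jb{v}\|g\|_{L^1_1},\qquad \Lambda_\epsilon\bar g\le\frac2\epsilon\|g\|_{L^1_1}.
\end{equation}
The first lemma measures the amount of gas which crosses a free trajectory.

\begin{lemma}\label{lem:flux}
Let $g$ be admissible and $0\le\epsilon<1$. For almost every $(x,v)$,
$$ \Big|\int_s^t(\Lambda_\epsilon g-\Lambda_\epsilon\bar g)^\sharp\,d\tau\Big|\le\sup_I\|g\|_{L^1}+\frac12\int_s^t\|\cT g\|_{L^1}\,d\tau. $$
\end{lemma}

\begin{proof}
Let $\zeta(y)=\frac12\sgn y-y$ for $|y|<\frac12$, extended periodically on $\TT$ and by zero on $\RR$. Then $|\zeta|\le\frac12$ and $\p_x(\zeta*g)=g-\bar g$, where the convolution is in $x$. Hence, for fixed $v$ and almost every $v_*$,
$$ (\p_t+v_1\p_x)(\zeta*g)(v_*)=(\zeta*\cT g)(v_*)+(v_1-v_{*1})(g-\bar g)(v_*). $$
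Define
$$ \Phi(\tau,x,v)=\int_{\jb{v_*}\ge\epsilon\jb{v}}\sgn(v_1-v_{*1})\,(\zeta*g)(\tau,x,v_*)\,dv_*. $$
It follows that
\begin{equation}\label{eq:Phi}
\cT\Phi=\Lambda_\epsilon g-\Lambda_\epsilon\bar g+\mathcal{R},\qquad |\Phi|\le\tfrac12\|g(\tau)\|_{L^1},\qquad|\mathcal{R}|\le\tfrac12\|\cT g(\tau)\|_{L^1}.
\end{equation}
Now integrate along a trajectory.
\end{proof}

The same identity gives the bilinear estimate for transversal waves.

\begin{lemma}\label{lem:bony}
Let $g$ be admissible and $m=\sup_I\|g\|_{L^1}$. Then
$$ \int_s^t\iint g\Lambda g\,dx\,dv\,d\tau\le m^2+m\int_s^t\|\cT g\|_{L^1}\,d\tau+\int_s^t\|g\|_{L^1_1}^2\,d\tau. $$
\end{lemma}

\begin{proof}
Taking $\epsilon=0$ in \eqref{eq:Phi}, we have
$$ g\Lambda g=\cT(g\Phi)-\Phi\,\cT g-g\mathcal{R}+g\Lambda\bar g. $$
Integrate in $(\tau,x,v)$, and use \eqref{eq:mean} and the bounds in \eqref{eq:Phi}.
\end{proof}

We also record the form in which we use the loss term.

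\begin{lemma}\label{lem:ode}
Let $y\ge0$ be absolutely continuous on $I$. Suppose that $y'+\ell y\le A\ell+\beta$, where $A\ge0$ is a constant and $\ell,\beta\ge0$ are integrable. Then
$$ y(t)\le e^{-\int_s^t\ell}\,y(s)+A+\int_s^t\beta\,d\tau. $$
\end{lemma}

\begin{proof}
Use Duhamel's formula and $\int_s^t\ell(\tau)e^{-\int_\tau^t\ell}\,d\tau\le1$.
\end{proof}

\section{Global Well-Posedness for the Boltzmann Equation}\label{sec:gwp}

Until Subsection \ref{sub:line} we take $x\in\TT$. Fix $k>6$ and put
$$ \kappa=\frac12\Big(1+\frac4{k-2}\Big)<1,\qquad\theta=\frac{1-\kappa}4. $$
Fix $\epsilon$ and $C_0$ as in Theorem \ref{thm:gain}. We start from the local theory.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(a)] If $0\le f_0\in L^\infty_k$, then \eqref{eq:B} has a solution on $[0,c_k/\|f_0\|_k]$.
\item[(b)] Let $f,g\in C([0,T];L^1)$ be nonnegative distributional solutions with
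$$ A=\esssup_{t,x}\int(f+g)\jb{v}^3\,dv<\infty. $$
Then $\|f(t)-g(t)\|_{L^1_2}\le e^{At}\|f(0)-g(0)\|_{L^1_2}$. The same holds for the Boltzmann equation on $\TT^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is proved in Subsection \ref{sub:local}.
\end{proof}

Define the entropy and a lower bound for its dissipation by
$$ H(f)=\iint f\log f\,dx\,dv,\qquad \cD(f)=\int|w|\Big(\sqrt{f'f'_*}-\sqrt{ff_*}\Big)^2d\sigma\,dv_*\,dv\,dx. $$

\begin{lemma}\label{lem:entropy}
Every solution conserves mass, momentum and energy, and for $s\le t$ it satisfies
\begin{equation}\label{eq:H}
H(f(t))+\int_s^t\cD(f)\,d\tau\le H(f(s)).
\end{equation}
\end{lemma}

\begin{proof}
This is proved in Subsection \ref{sub:entropy}.
\end{proof}

Let $f$ be the solution with data $f_0$ on its maximal interval $[0,T_*)$, and let $E=\|f_0\|_{L^1_2}$. Unless we indicate otherwise, constants now depend only on $k$, $M$ and $\|f_0\|_k$. Since $f\log(1/f)\le|v|^2f+e^{-|v|^2}$, Lemma \ref{lem:entropy} gives
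\begin{equation}\label{eq:apriori}
\sup_{t<T_*}\iint f\log^+f\,dx\,dv+\int_0^{T_*}\cD(f)\,d\tau\le C.
\end{equation}
Consequently $f_{hi}$ is small for large $K$, uniformly in time:
\begin{equation}\label{eq:hi}
\|f_{hi}\|_{L^1}\le\frac{E}{K^2}+\frac{C}{\log K},\qquad\|f_{hi}\|_{L^1_1}\le\big(E\|f_{hi}\|_{L^1}\big)^{\frac12}.
\end{equation}

The deviation of $f$ from a free solution is measured by
$$ q(t)=\|Q(f,f)(t)\|_{L^1}. $$

\begin{lemma}[Almost conservation law]\label{lem:almost}
For $0\le s\le t<T_*$,
$$ \int_s^tq\,d\tau\le C(1+t-s)^{\frac12}\Big(\int_s^t\cD(f)\,d\tau\Big)^{\frac12}. $$
\end{lemma}

\begin{proof}
Let $\nu=\iint fLf\,dx\,dv$ be the total collision rate, and put
$$ N=\int_s^t\nu\,d\tau,\qquad D=\int_s^t\cD(f)\,d\tau. $$
Note that $N<\infty$, because $t<T_*$. Factoring $f'f'_*-ff_*$ as a difference of squares and using Cauchy--Schwarz, we find $q\le2(\nu\cD)^{1/2}$. Hence
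\begin{equation}\label{eq:qND}
\int_s^tq\,d\tau\le2(ND)^{\frac12}.
\end{equation}
It remains to prove that $N\le C(1+t-s)$.

Pairs with $|w_1|>\frac14|w|$ contribute at most $4\iint f\Lambda f$ to $\nu$. For the other pairs we use
$$ ff_*\le2f'f'_*+2\Big(\sqrt{f'f'_*}-\sqrt{ff_*}\Big)^2. $$
We have $v'-v'_*=|w|\sigma$, and $\sigma_1$ is uniformly distributed on $[-1,1]$. Exchanging primed and unprimed velocities therefore gives
$$ \int|w|\ind_{|w_1|\le\frac14|w|}\,f'f'_*\,d\sigma\,dv_*\,dv\,dx=\int|w|\ind_{|\sigma_1|\le\frac14}\,ff_*\,d\sigma\,dv_*\,dv\,dx=\frac\nu4. $$
Thus $\nu\le4\iint f\Lambda f+\frac12\nu+2\cD$, that is, $\nu\le8\iint f\Lambda f+4\cD$. By Lemma \ref{lem:bony} and \eqref{eq:qND},
$$ N\le8M^2+16M(ND)^{\frac12}+8E^2(t-s)+4D. $$
Finally $16M(ND)^{1/2}\le\frac12N+128M^2D$, and $D\le C$ by \eqref{eq:apriori}.
\end{proof}

We next show that the loss term damps every trajectory, although $f$ may vanish on open sets. Let
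$$ d(s,t)=\esssup_{x,v}\,\exp\Big(-\int_s^t(Lf)^\sharp\,d\tau\Big)\le1. $$

\begin{lemma}\label{lem:damping}
There are $C,c>0$ such that $d(s,t)\le Ce^{-c(t-s)}$ for $0\le s\le t<T_*$.
\end{lemma}

\begin{proof}
By \eqref{eq:hi} we can fix $K$ with $\|f_{hi}\|_{L^1}\le M/4$ at all times. The mass of $f_{low}$ in a slab $\{|v_{*1}-v_1|\le\eta\}$ is at most $2\pi K^3\eta$. Choose $\eta$ so that this equals $M/4$. Since $\bar f$ is the spatial mean of $f$, we get $\Lambda\bar f\ge\eta M/2$ everywhere. As $Lf\ge\Lambda f$, Lemmas \ref{lem:flux} and \ref{lem:almost} give
$$ \int_s^t(Lf)^\sharp\,d\tau\ge\frac{\eta M}2(t-s)-M-C(1+t-s)^{\frac12}\ge\frac{\eta M}4(t-s)-C. \qedhere $$
\end{proof}

We can now estimate $\|f\|_k$ over one time step.

\begin{lemma}\label{lem:step}
There is a constant $C_1=C_1(k)$ with the following property. For each $\mu>0$ there is a constant $C_\mu$ such that, for $0\le s\le t<T_*$ and $X=\sup_{[s,t]}\|f\|_k$,
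$$ \|f(t)\|_k\le d(s,t)\|f(s)\|_k+X\Big(\kappa+C_1\mu(1+t-s)+C_1\int_s^tq\,d\tau\Big)+C_\mu(1+t-s). $$
\end{lemma}

\begin{proof}
Use \eqref{eq:hi} to choose $K$ with $\|f_{hi}\|_{L^1_1}\le\mu$ at all times. By the chain rule $|\cT f_{hi}|\le|Q(f,f)|$. Hence Lemma \ref{lem:flux} and \eqref{eq:mean} give
$$ \int_s^t(\Lambda_\epsilon f_{hi})^\sharp\,d\tau\le\frac2\epsilon\mu(t-s)+\mu+\frac12\int_s^tq\,d\tau. $$
If $\epsilon\jb{v}\le\jb{K}$, the same estimates and Lemma \ref{lem:almost} give
$$ \int_s^t(\Lambda f)^\sharp\,d\tau\le\jb{v}E(t-s)+M+\frac12\int_s^tq\,d\tau\le C_\mu(1+t-s). $$
Put $y=\jb{v}^kf^\sharp$ and $\ell=(Lf)^\sharp$. By Corollary \ref{cor:gain},
$$ y'+\ell y\le\kappa X\ell+X\big(C_0(\Lambda_\epsilon f_{hi})^\sharp+\mu\big)+C_{K,\mu}\ind_{\epsilon\jb{v}\le\jb{K}}(\Lambda f)^\sharp. $$
The result follows from Lemma \ref{lem:ode}.
\end{proof}

We now prove parts (i) and (ii) of Theorem \ref{thm:torus}. Part (iii) is proved in Subsection \ref{sub:regularity}.

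\medskip
\textbf{Global existence.} Choose $\mu$ with $2C_1\mu\le\theta$. Suppose that $[s,t]\subset[0,T_*)$ satisfies
\begin{equation}\label{eq:short}
t-s\le1,\qquad C_1\int_s^tq\,d\tau\le\theta.
\end{equation}
The quantity $X=\sup_{[s,t]}\|f\|_k$ is finite. Lemma \ref{lem:step}, applied on $[s,t']$ for each $t'\in[s,t]$, gives
$$ X\le\|f(s)\|_k+(1-2\theta)X+2C_\mu. $$
Hence $X\le C(1+\|f(s)\|_k)$. By Lemma \ref{lem:almost} and \eqref{eq:apriori}, any interval of length at most one can be divided into a bounded number of intervals satisfying \eqref{eq:short}. Therefore
\begin{equation}\label{eq:unit}
\|f(t)\|_k\le C\big(1+\|f(s)\|_k\big)\qquad\text{if }0\le s\le t<T_*\text{ and }t-s\le1.
\end{equation}
So $\|f(t)\|_k$ is bounded on bounded time intervals, and Lemma \ref{lem:local} shows that $T_*=\infty$.

\medskip
\textbf{Bound for large times.} By Lemma \ref{lem:damping} there is $T_0\ge1$ such that $d(t-T_0,t)\le\theta$ for all $t\ge T_0$. Now choose $\mu$ with $C_1\mu(1+T_0)\le\theta$, and let $Y_n=\sup_{[0,nT_0]}\|f\|_k$. We call $n\ge1$ \emph{good} if
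$$ C_1\int_{(n-1)T_0}^{(n+1)T_0}q\,d\tau\le\theta. $$
If $n$ is not good, then by Lemma \ref{lem:almost} the integral of $\cD(f)$ over this interval is at least a fixed positive constant. By \eqref{eq:apriori}, the number of such $n$ is at most $C$.

Let $n$ be good and $t\in[nT_0,(n+1)T_0]$. Lemma \ref{lem:step} with $s=t-T_0$ gives
$$ \|f(t)\|_k\le(\kappa+3\theta)Y_{n+1}+C=(1-\theta)Y_{n+1}+C. $$
Hence $Y_{n+1}\le\max\{Y_n,C/\theta\}$. For the boundedly many other $n$, and for $n=0$, \eqref{eq:unit} gives $Y_{n+1}\le C(1+Y_n)$. Thus $\sup_nY_n\le C$. Together with Lemma \ref{lem:local}(b), this proves uniqueness and part (i).

\medskip
\textbf{Convergence in $L^1$.} By Lemma \ref{lem:almost} and \eqref{eq:apriori}, for each fixed $T$,
\begin{equation}\label{eq:qzero}
\int_t^{t+T}q\,d\tau\to0\qquad\text{as }t\to\infty.
\end{equation}
So $f(t+s,x,v)-f(t,x-sv_1,v)$ tends to zero in $L^1$, uniformly for $0\le s\le T$. By part (i), it also tends to zero in $L^1_2$.

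Let $\varphi$ be one of $1,v_1,v_2,v_3,|v|^2$, and set $u(x,v_1)=\int f(t,x,v)\varphi(v)\,dv_2\,dv_3$. Then $\|u\|_{L^2}\le C$ and $\iint u=\int\cM\varphi$. Let $\widehat u_n(v_1)$ be the Fourier coefficients of $u$ in $x$. By Plancherel's theorem in $x$ and in $s$,
$$ \int_\RR\Big\|\int u(x-sv_1,v_1)\,dv_1-\iint u\Big\|_{L^2(\TT)}^2ds=\sum_{n\ne0}\frac{\|\widehat u_n\|_{L^2}^2}{|n|}\le C. $$
It follows that the function
$$ e(t)=q(t)+\sum_\varphi\Big\|\int\big(f(t)-\cM\big)\varphi\,dv\Big\|_{L^1(\TT)} $$
satisfies $\limsup_{t\to\infty}\frac1T\int_t^{t+T}e\,d\tau\le CT^{-1/2}$ for every $T$. Hence $e(t_n)\to0$ for some sequence $t_n\to\infty$.

Pass to a subsequence. Then for almost every $x$, the functions $h_n=f(t_n,x,\cdot)$ are bounded in $L^\infty_k(\RR^3)$, their five moments converge to those of $\cM$, and $Q(h_n,h_n)\to0$ in $L^1(\RR^3)$. Fix such an $x$. Any subsequence has a further subsequence along which $h_n$ has a weak-$*$ limit $h$, and $Q(h_n,h_n)\to0$ almost everywhere. The function $h$ has the moments of $\cM$, so $Lh_n\to Lh>0$ pointwise. By Lemma \ref{lem:compact} below,
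$$ h_n=\frac{Q^+(h_n,h_n)-Q(h_n,h_n)}{Lh_n}\to\frac{Q^+(h,h)}{Lh}\qquad\text{almost everywhere.} $$
This limit must equal $h$. So $h_n\to h$ in $L^1$, and $h$ is a stationary solution. By \eqref{eq:H} we have $\cD(h)=0$. Thus $h$ is a Maxwellian \cite[Chapter 3]{CIP}, and $h=\cM$.

Dominated convergence now gives $f(t_n)\to\cM$ in $L^1(\TT\times\RR^3)$, and $H(f(t_n))\to H(\cM)$. Since $H(f(t))$ is nonincreasing, the Csisz\'ar--Kullback inequality shows that
\begin{equation}\label{eq:L1conv}
\|f(t)-\cM\|_{L^1}^2\le2M\big(H(f(t))-H(\cM)\big)\to0.
\end{equation}

\medskip
\textbf{Uniform convergence.} Let $h=f-\cM$. It is bounded in $L^\infty_k$, and
\begin{equation}\label{eq:h}
\cT h+hLf=S,\qquad S=Q^+(f+\cM,h)-\cM Lh.
\end{equation}
We have $\cM|Lh|\le C\int|h_*|\jb{v_*}\,dv_*$. For $0<\eta<1$, the regions $|v_1-v_{*1}|\le\eta$ and $\jb{v_*}\ge1/\eta$ contribute at most $C\eta$ to this integral. The rest contributes at most $\eta^{-2}\Lambda|h|$. Combining this with Lemma \ref{lem:plane} below, we get
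$$ |S|\le C\big(\eta+\eta^{-2}\Lambda|h|\big). $$

Now $\big|\cT|h|\big|\le|Q(f,f)|$, and $\|h(t)\|_{L^1_1}\to0$ by \eqref{eq:L1conv} and part (i). So Lemma \ref{lem:flux}, \eqref{eq:mean} and \eqref{eq:qzero} show that, for fixed $T$ and $R$,
$$ \int_{t-T}^t(\Lambda|h|)^\sharp\,d\tau\to0\qquad\text{as }t\to\infty, $$
uniformly in $x$ and $|v|\le R$. We apply Lemmas \ref{lem:ode} and \ref{lem:damping} to \eqref{eq:h} for $|v|\le R$, and part (i) for $|v|>R$. This gives
$$ \limsup_{t\to\infty}\|h(t)\|_0\le C\big(e^{-cT}+T\eta+R^{-k}\big). $$
Let $\eta\to0$, and then $T,R\to\infty$. We conclude that $\|h(t)\|_0\to0$. By interpolation, $\|h(t)\|_j\to0$ for every $j<k$.

\medskip
\textbf{The exponential rate.} Put $\|h\|_Y=\int\jb{v}^3\|h(\cdot,v)\|_{L^\infty_x}\,dv$. We use the following theorem of Gualdani, Mischler and Mouhot \cite[Theorem 1.1 and Section 5]{GMM} for hard spheres on $\TT^3$.

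\emph{There are $\delta,c,C>0$ with the following property. If $g_0\ge0$ has the mass, momentum and energy of $\cM$, and $\|g_0-\cM\|_Y\le\delta$, then there is a global nonnegative solution $g$ with data $g_0$ and $\|g(t)-\cM\|_Y\le Ce^{-ct}$.}

In \cite{GMM} the Maxwellian and the torus are normalised, which affects only the constants. Since $\|h\|_Y\lesssim\|h\|_j$ for $6<j<k$, the theorem applies to $g_0=f(t_0)$ once $t_0$ is large. By Lemma \ref{lem:local}(b) we have $g(t)=f(t_0+t)$. Hence $\|h(t)\|_Y$ decays exponentially.

We now allow constants to depend on $f_0$. Splitting the integral at $|b|=\rho$ gives
$$ \int\frac{|h(v+b)|}{|b|}\,db\le C\rho^2+\rho^{-1}\|h\|_Y. $$
Optimising in $\rho$ and using Lemma \ref{lem:plane}, we get $\|S(t)\|_0\le C\|h(t)\|_Y^{2/3}$. Lemmas \ref{lem:ode} and \ref{lem:damping}, applied to \eqref{eq:h} on $[t/2,t]$, then give $\|h(t)\|_0\le Ce^{-ct}$. Part (ii) follows by interpolation with part (i).

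\subsection{Proof of Lemma \ref{lem:local}}\label{sub:local}

We begin with (b), where the argument is classical \cite{Ark72,DiB}. Put $h=f-g$ and $F=f+g$, so that $\cT h=Q(F,h)$. The gain and loss terms lie in $L^\infty_tL^1_2$, and
$$ \int Q(F,h)\varphi\,dv=\frac12\int|w|\,hF_*\big(\varphi'+\varphi'_*-\varphi-\varphi_*\big)\,d\sigma\,dv_*\,dv. $$
Take $\varphi=\jb{v}^2\sgn h$. Since $\jb{v'}^2+\jb{v'_*}^2=\jb{v}^2+\jb{v_*}^2$, we have
$$ h\big(\varphi'+\varphi'_*-\varphi-\varphi_*\big)\le2|h|\jb{v_*}^2. $$
Using $|w|\le\jb{v}\jb{v_*}$, we get $\frac d{dt}\|h\|_{L^1_2}\le A\|h\|_{L^1_2}$, which proves (b). The same computation works on $\TT^3$, and for any kernel $B(|w|)$ with $0\le B\le|w|$.

To prove (a), let $Q_n$, $Q_n^+$ and $L_n$ be the operators with kernel $\min\{|w|,n\}$. By \eqref{eq:trunc} below, for $f\ge0$,
\begin{equation}\label{eq:Qn}
\jb{v}^kQ_n^+(f,f)\le\kappa\|f\|_kL_nf+C\|f\|_k^2,
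\end{equation}
with $C$ independent of $n$. Applying this to $\jb{v}^{-k}$ shows that $Q_n^+$ is a bounded bilinear map on $L^\infty_k$. So is $(f,g)\mapsto fL_ng$.

Consider the map which sends $f\ge0$ to the solution $g\ge0$ of
\begin{equation}\label{eq:iteration}
\cT g+gL_nf=Q_n^+(f,f),\qquad g(0)=f_0.
\end{equation}
For a short time, it is a contraction on the nonnegative part of a ball in $L^\infty_tL^\infty_k$. We obtain a solution $f_n\ge0$ of the truncated equation, which can be continued as long as it stays bounded in $L^\infty_k$.

The function $X(T)=\sup_{[0,T]}\|f_n\|_k$ is continuous. By \eqref{eq:Qn} and Lemma \ref{lem:ode},
$$ X\le\|f_0\|_k+\kappa X+CTX^2. $$
A continuity argument gives $X\le2\|f_0\|_k/(1-\kappa)$ for $T\le c_k/\|f_0\|_k$, uniformly in $n$.

For $m>n$ we have
$$ \cT(f_n-f_m)=Q_n(f_n+f_m,f_n-f_m)+(Q_n-Q_m)(f_m,f_m). $$
To bound the last term, note that
$$ |w|\ind_{|w|>n}\big(\jb{v}^2+\jb{v_*}^2\big)\lesssim\jb{v}^3\ind_{|v|>\frac n2}+\jb{v_*}^3\ind_{|v_*|>\frac n2}. $$
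Its $L^1_2$ norm is therefore at most $Cn^{6-k}\|f_m\|_k\|f_m\|_{L^1}$. By the computation in (b), $f_n$ is a Cauchy sequence in $C([0,T];L^1_2)$. The limit is nonnegative, is bounded in $L^\infty_k$, and solves \eqref{eq:B}. \qed

\subsection{Proof of Lemma \ref{lem:entropy}}\label{sub:entropy}

By \eqref{eq:crude}, the gain and loss terms are bounded in $L^\infty_{k-1}\subset L^1_2$. So we may integrate \eqref{eq:B} against $1$, $v$ and $|v|^2$, which gives the conservation laws.

For $0<\eta<\frac12$ put $f_\eta=f+\eta e^{-|v|^2}$. Then
$$ \cT f_\eta=Q(f_\eta,f_\eta)+S_\eta,\qquad\|S_\eta\|_{L^1_2}\lesssim\eta,\qquad|1+\log f_\eta|\lesssim\jb{v}^2\log\frac1\eta, $$
with constants depending on $f$. We multiply the equation by $1+\log f_\eta$ and integrate. The usual symmetrisation, together with the inequality $(a-b)\log\frac ab\ge4(\sqrt a-\sqrt b)^2$, gives
$$ H(f_\eta(t))+\int_s^t\cD(f_\eta)\,d\tau\le H(f_\eta(s))+O\Big(\eta\log\frac1\eta\Big). $$
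Let $\eta\to0$, using dominated convergence for $H$ and Fatou's lemma for $\cD$. \qed

\subsection{Proof of Theorem \ref{thm:torus}(iii)}\label{sub:regularity}

Fix $T>0$.

\medskip
\textbf{Smoothness.} We first prove a linear estimate. Suppose that $F\ge0$ satisfies $\|F\|_{k+1}\le A$ on $[0,T]$, and that $h\in L^\infty_tL^\infty_k$ solves $\cT h=Q(F,h)+S$. We claim that
\begin{equation}\label{eq:linearised}
\sup_{[0,T]}\|h\|_k\le C(k,A,T)\Big(\|h(0)\|_k+\sup_{[0,T]}\|S\|_k\Big).
\end{equation}
Fix $v$. By Lemma \ref{lem:slow}, the part of $F$ with $\jb{v_*}<\epsilon\jb{v}$ contributes at most $\frac\kappa2\|h\|_kLF$ to $\jb{v}^k|Q^+(F,h)(v)|$. The other part of $F$ has $L^\infty_k$ norm at most $A/(\epsilon\jb{v})$. By \eqref{eq:crude} it contributes at most $CA\|h\|_k$. We also have $\jb{v}^kF|Lh|\le CA\|h\|_k$.

Apply Lemma \ref{lem:ode} with $y=\jb{v}^k|h|^\sharp$ and $\ell=\frac12(LF)^\sharp$. Then $X=\sup_{[s,t]}\|h\|_k$ satisfies
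$$ X\le\|h(s)\|_k+\big(\kappa+CA(t-s)\big)X+\int_s^t\|S\|_k\,d\tau. $$
Iterating over short intervals proves \eqref{eq:linearised}.

Now suppose that $f_0$ and its derivatives lie in every $L^\infty_j$. By part (i) and uniqueness, $f$ is bounded in every $L^\infty_j$. Let $Z$ denote the commuting vector fields $\p_x$, $t\p_x+\p_{v_1}$, $\p_{v_2}$ and $\p_{v_3}$. Their flows commute with $\cT$ and $Q$. Assume by induction that $Z^\alpha f$ is bounded on $[0,T]$ in every $L^\infty_j$, for $|\alpha|\le n$. Let $h$ be a difference quotient of $Z^\alpha f$ along one of the flows, with $|\alpha|=n$. Then $\cT h=Q(F,h)+S$ with $F\ge0$, as follows.
\begin{itemize}
\item If $n=0$, then $F$ is the sum of $f$ and its translate, and $S=0$.
\item If $n\ge1$, then $F=2f$. By the Leibniz rule, $S$ is a sum of terms $Q(g_1,g_2)$, where each $g_i$ is a translate of a derivative of order at most $n$, or a difference quotient of a derivative of order at most $n-1$.
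\end{itemize}
By \eqref{eq:crude}, $S$ is bounded in every $L^\infty_j$, uniformly in the increment. Since \eqref{eq:linearised} holds for every $k>6$, the same is true of $h$. This closes the induction. Time derivatives are obtained from the equation.

\medskip
\textbf{Gaussian bounds.} Suppose that $f_0\lesssim e^{-2\alpha_1|v|^2}$ with $0<\alpha_1\le1$. For a small $\alpha_0\in(0,\alpha_1]$, set
$$ \lambda=\frac{\alpha_0}{2T},\qquad\alpha(t)=\alpha_0-\lambda t,\qquad g=e^{\alpha(t)|v|^2}f,\qquad X(t)=\sup_{[0,t]}\|g\|_k. $$
Since $|v|^2\le|v'|^2+|v'_*|^2$, we have
$$ \cT g+\big(Lf+\lambda|v|^2\big)g=e^{\alpha|v|^2}Q^+(f,f)\le Q^+(g,g). $$
As $\tau\to0$ we have $\sup_v\jb{v}\int_0^\tau e^{-\lambda|v|^2s}\,ds\to0$. Together with \eqref{eq:crude}, this shows that the iteration \eqref{eq:iteration}, without truncation, is a contraction for a short time in the norm $\sup\|g\|_k$. By uniqueness, for each $B$ there is $\tau=\tau(B,\lambda)>0$ such that
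\begin{equation}\label{eq:gausslocal}
X(t)\le B\quad\Longrightarrow\quad X(\min\{t+\tau,T\})\le2B.
\end{equation}

Now let $X=X(t)$ be finite. If $|v|^2\le1/\alpha_0$, then $\jb{v}^kg\le3\sup\|f\|_k$. Suppose instead that $|v|^2>1/\alpha_0$. Since $0\le g-f\le\alpha_0|v|^2g$ and $k>6$, we have
$$ Lg\le Lf+CX\alpha_0|v|,\qquad\Lambda_\epsilon g\le CX\jb{v}^{-2}\le CX\alpha_0|v|. $$
Also $\alpha_0|v|\le2T\sqrt{\alpha_0}\,\lambda|v|^2$. So Theorem \ref{thm:gain} gives
$$ \jb{v}^kQ^+(g,g)\le\big(\kappa X+CT\sqrt{\alpha_0}X^2\big)\big(Lf+\lambda|v|^2\big). $$
By Lemma \ref{lem:ode},
$$ X\le B_0+\kappa X+CT\sqrt{\alpha_0}X^2,\qquad B_0=3\sup_t\|f\|_k+\|e^{\alpha_1|v|^2}f_0\|_k. $$
Take $B=2B_0/(1-\kappa)$, and choose $\alpha_0$ so that $CT\sqrt{\alpha_0}(2B)^2\le B_0$. Then $X\le2B$ implies $X\le B$. With \eqref{eq:gausslocal} this gives $X(T)\le B$, so $f\le Be^{-\alpha_0|v|^2/2}$ on $[0,T]$. \qed

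\subsection{Proof of Theorem \ref{thm:line}}\label{sub:line}

Let $x\in\RR$ and $m(x,v)=1+x^2+|v|^2$. From $|w|(m+m_*)\lesssim m\jb{v_*}^3+m_*\jb{v}^3$ we obtain
\begin{equation}\label{eq:line}
\|mQ^+(f,g)\|_{L^1}+\|mfLg\|_{L^1}\lesssim\|mf\|_{L^1}\|g\|_k+\|f\|_k\|mg\|_{L^1}.
\end{equation}
The same bound holds for the truncated kernels, uniformly in $n$. On bounded time intervals, free transport changes $m$ by a bounded factor. Hence the iterates in Subsection \ref{sub:local} stay bounded in $L^1(m\,dx\,dv)$, and by Gronwall's inequality so do the $f_n$, uniformly in $n$. The rest of the proof of Lemma \ref{lem:local} is unchanged.

By \eqref{eq:line}, mass and energy are conserved, and $\frac d{dt}\iint x^2f=2\iint xv_1f$. Therefore $\|mf(t)\|_{L^1}\lesssim(1+t)^2$. In Subsection \ref{sub:entropy} we take
$$ f_\eta=f+\eta e^{-(x-tv_1)^2-|v|^2} $$
and replace the weight $\jb{v}^2$ by $m$. This proves \eqref{eq:H}.

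Suppose that $T_*<\infty$. Since $f\log(1/f)\le mf+e^{-m}$, the bounds \eqref{eq:apriori} and \eqref{eq:hi} hold, with constants depending also on $T_*$ and $\|mf_0\|_{L^1}$. Section \ref{sec:linear} applies on $\RR$. So Lemmas \ref{lem:almost} and \ref{lem:step} and the estimate \eqref{eq:unit} follow exactly as before; their proofs do not use Lemma \ref{lem:damping}. Thus $\|f(t)\|_k$ is bounded on $[0,T_*)$, which contradicts Lemma \ref{lem:local}(a). \qed

\section{Bilinear Estimates}\label{sec:bilinear}

In this section all functions depend on $v$ only, and $k>4$. We use Carleman's representation of the gain term \cite{Carleman}. Write
$$ v'=v+a,\qquad v'_*=v+b,\qquad v_*=v+a+b, $$
so that $a\cdot b=0$. For fixed $u=a+b$ we have $a\cdot b=\frac14|u|^2-|a-\frac u2|^2$. Hence $\delta(a\cdot b)\,da=\pi|u|\,d\sigma$, and
\begin{equation}\label{eq:carleman}
\begin{split}
Q^+(f,g)(v)&=\frac1\pi\iint f(v+a)g(v+b)\,\delta(a\cdot b)\,da\,db\\
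&=\frac1\pi\int_{\RR^3}\frac{g(v+b)}{|b|}\int_{b^\perp}f(v+a)\,da\,db.
\end{split}
\end{equation}
The roles of $a$ and $b$ may be exchanged. The plane $v+b^\perp$ has distance $\rho=|v\cdot b|/|b|$ from the origin, and polar coordinates give
\begin{equation}\label{eq:planeint}
\int_{b^\perp}\jb{v+a}^{-k}\,da=\frac{2\pi}{k-2}\jb{\rho}^{2-k}.
\end{equation}

The null structure comes from the following observation. If $b$ is almost orthogonal to the first coordinate axis, then most vectors $a\in b^\perp$ are not.

\begin{lemma}\label{lem:null}
Let $0\le f\in L^\infty_k$ and $0<\delta\le\frac12$. Then
$$ Q^+(f,f)\le\|f\|_{L^\infty}\big(3\delta Lf+3\delta^{-2}\Lambda f\big). $$
\end{lemma}

\begin{proof}
We may assume that $\|f\|_{L^\infty}=1$. By symmetry, we restrict \eqref{eq:carleman} to $|a|\le|b|$ and multiply by two. This region is covered by three cases.

\medskip
\textbf{$\bullet$ Case 1 ($|b_1|>\delta|b|$).} We bound $f(v+a)$ by one, and integrate $a$ over the disc of radius $|b|$ in $b^\perp$. The contribution is at most
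$$ 2\int_{|b_1|>\delta|b|}|b|f(v+b)\,db\le2\delta^{-1}\Lambda f(v). $$

\textbf{$\bullet$ Case 2 ($|a_1|>\delta|b|$).} We bound $f(v+b)$ by one, and integrate $b$ over the disc of radius $|a_1|/\delta$ in $a^\perp$. The contribution is at most
$$ 2\delta^{-2}\int\frac{a_1^2}{|a|}f(v+a)\,da\le2\delta^{-2}\Lambda f(v). $$

\textbf{$\bullet$ Case 3 ($|a_1|,|b_1|\le\delta|b|$).} The linear functional $a\mapsto a_1$ on $b^\perp$ has norm $(1-b_1^2/|b|^2)^{1/2}\ge\sqrt3/2$. So $a$ lies in the disc of radius $|b|$, and also in a strip of width $4\delta|b|/\sqrt3$. This set has area at most $8\delta|b|^2/\sqrt3$. Bounding $f(v+a)$ by one, we see that the contribution is at most
$$ \frac{16\delta}{\sqrt3\,\pi}\int|b|f(v+b)\,db\le3\delta Lf(v). $$

Since $2\delta^{-1}\le\delta^{-2}$, the lemma follows.
\end{proof}

The weight $\jb{v}^k$ is handled by the classical estimate for collisions with a slow particle. Given $\kappa$ satisfying \eqref{eq:kappa}, we take any $0<\epsilon<\frac13$ such that
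$$ \frac4{k-2}(1-3\epsilon)^{-k}\le\kappa. $$

\begin{lemma}\label{lem:slow}
Fix $v$. Let $h,g\in L^\infty_k$, where $g\ge0$ is supported in $\{\jb{v_*}\le\epsilon\jb{v}\}$. Then
$$ 2\jb{v}^k|Q^+(h,g)(v)|\le\kappa\|h\|_kLg(v). $$
The same estimate holds with $Q_n^+$ and $L_n$ in place of $Q^+$ and $L$.
\end{lemma}

\begin{proof}
Let $z=v+b$ lie in the support of $g$. Then $1\le\epsilon\jb{v}$ and $|z|\le\epsilon\jb{v}$. Hence $|v|\ge(1-\epsilon)\jb{v}$, and
$$ |b|\ge(1-2\epsilon)\jb{v},\qquad\rho=\frac{|(z-b)\cdot b|}{|b|}\ge|b|-|z|\ge(1-3\epsilon)\jb{v}. $$
By \eqref{eq:planeint},
$$ \frac{2\jb{v}^k}{\pi|b|}\int_{b^\perp}\jb{v+a}^{-k}\,da\le\frac4{k-2}(1-3\epsilon)^{-k}|b|\le\kappa|b|. $$
Insert this into \eqref{eq:carleman}. For the truncated kernel, \eqref{eq:carleman} contains the extra factor $\min\{1,n/|a+b|\}$. Since $a\cdot b=0$, this is at most $\min\{1,n/|b|\}$.
\end{proof}

\begin{proof}[Proof of the estimate \eqref{eq:gain}]
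Fix $v$. Write $f=f^s+f^r$, where $f^s$ is the restriction of $f$ to $\{\jb{v_*}<\epsilon\jb{v}\}$. Then
$$ Q^+(f,f)\le2Q^+(f,f^s)+Q^+(f^r,f^r). $$
By Lemma \ref{lem:slow}, $2\jb{v}^kQ^+(f,f^s)\le\kappa\|f\|_kLf^s$. We also have $\jb{v}^k\|f^r\|_{L^\infty}\le\epsilon^{-k}\|f\|_k$. Choose $\delta\le\frac12$ with $3\delta\epsilon^{-k}\le\kappa$. Then Lemma \ref{lem:null} gives
$$ \jb{v}^kQ^+(f^r,f^r)\le\|f\|_k\big(\kappa Lf^r+3\delta^{-2}\epsilon^{-k}\Lambda f^r\big). $$
Since $Lf^s+Lf^r=Lf$ and $\Lambda f^r(v)=\Lambda_\epsilon f(v)$, we obtain \eqref{eq:gain}.
\end{proof}

In this proof $\Lambda f^r(v)\le Lf^r(v)\le\frac2\epsilon\|f\|_{L^1_1}\lesssim\|f\|_k$. As $Q_n^+(f^r,f^r)\le Q^+(f^r,f^r)$, the same decomposition gives
\begin{equation}\label{eq:trunc}
\jb{v}^kQ_n^+(f,f)\le\kappa\|f\|_kL_nf+C\|f\|_k^2,
\end{equation}
uniformly in $n$.

The next estimate is used for bounded velocities.

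\begin{lemma}\label{lem:plane}
For $g,h\in L^\infty_k$ and $\eta>0$,
$$ |Q^+(g,h)(v)|\lesssim\|g\|_k\int\frac{|h(v+b)|}{|b|}\,db\lesssim\|g\|_k\big(\eta\|h\|_k+\eta^{-2}\Lambda|h|(v)\big). $$
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:carleman} and \eqref{eq:planeint}. For the second, we use $|b|^{-1}\le\eta^{-2}|b_1|$ where $|b_1|>\eta$. The slab $|b_1|\le\eta$ contributes at most
$$ 2\eta\|h\|_k\sup_{p\in\RR^2}\int_{\RR^2}\frac{\jb{p+y}^{-k}}{|y|}\,dy\lesssim\eta\|h\|_k. \qedhere $$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gain}]
We have
$$ Q^+(f,f)\le Q^+(f_{hi},f_{hi})+2Q^+(f_{low},f). $$
By \eqref{eq:gain},
$$ \jb{v}^kQ^+(f_{hi},f_{hi})\le\|f\|_k\big(\kappa Lf_{hi}+C_0\Lambda_\epsilon f_{hi}\big). $$
If $\epsilon\jb{v}>\jb{K}$, Lemma \ref{lem:slow} gives $2\jb{v}^kQ^+(f_{low},f)\le\kappa\|f\|_kLf_{low}$, and we add the two bounds. If $\epsilon\jb{v}\le\jb{K}$, we use Lemma \ref{lem:plane} and $\|f_{low}\|_k\le K\jb{K}^k$ to get
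$$ 2\jb{v}^kQ^+(f_{low},f)\le C_K\big(\eta\|f\|_k+\eta^{-2}\Lambda f\big). $$
Now take $\eta=\mu/C_K$.
\end{proof}

The last lemma is an elementary form of the compactness of the gain term, which was discovered by Lions \cite{Lions}.

\begin{lemma}\label{lem:compact}
Let $h_n$ be bounded in $L^\infty_k$ and converge weak-$*$ to $h$. Then $Q^+(h_n,h_n)(v)\to Q^+(h,h)(v)$ for every $v$.
\end{lemma}

\begin{proof}
Fix $v$. For $\omega\in S^2$ set $G(\omega)=\int_0^\infty h(v+r\omega)\,r\,dr$, and define $G_n$ from $h_n$ in the same way. Let $\mathcal{F}G(\omega)$ be the integral of $G$ over the great circle orthogonal to $\omega$. In polar coordinates, \eqref{eq:carleman} reads
\begin{equation}\label{eq:funk}
Q^+(h,h)(v)=\frac1\pi\int_{S^2}G\,\mathcal{F}G\,d\omega,
\end{equation}
where $d\omega$ is surface measure. On spherical harmonics of degree $j$, the Funk transform $\mathcal{F}$ acts as multiplication by $2\pi P_j(0)$, where $P_j$ is the Legendre polynomial. Since $P_j(0)\to0$, it is compact on $L^2(S^2)$. The functions $G_n$ are bounded and converge weakly to $G$ in $L^2(S^2)$, so the lemma follows.
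\end{proof}

\section{Counter Examples}\label{sec:counter}

We finish the proof of Theorem \ref{thm:gain} by showing that \eqref{eq:kappa} is sharp up to equality. We also show that the loss term and the hard sphere scaling are both needed in our estimates.

\begin{proposition}\label{prop:counter}
Let $k>4$.
\begin{enumerate}
\item[(a)] If \eqref{eq:gain} holds for some $\epsilon>0$ and some $C_0$, then $\kappa\ge\frac4{k-2}$.
\item[(b)] There is no constant $C$ such that $Q^+(f,f)(v)\le C\|f\|_{L^\infty}\Lambda f(v)$ for all $v$ and all bounded, compactly supported $f\ge0$.
\item[(c)] Let $0\le\gamma<1$, and replace $|w|$ by $|w|^\gamma$ in the definitions of $Q^+$ and $L$. Then \eqref{eq:gain} fails whenever $\kappa<1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{$\bullet$ Proof of (a).} Take $f=\jb{\cdot}^{-k}$ and let $|v|\to\infty$. Then
$$ \frac{Lf(v)}{|v|}\to\int f,\qquad\Lambda_\epsilon f(v)\lesssim|v|^{4-k}\to0. $$
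Fix $R$. Since $|v+a|^2+|v+b|^2\ge|v|^2$, the regions $|v+b|\le R$ and $|v+a|\le R$ in \eqref{eq:carleman} are disjoint for large $|v|$. They make equal contributions. On the first region, $|b|/|v|\to1$ and $\rho/|v|\to1$ uniformly. By \eqref{eq:planeint},
$$ \liminf_{|v|\to\infty}\frac{\jb{v}^kQ^+(f,f)(v)}{|v|}\ge\frac4{k-2}\int_{|z|\le R}f(z)\,dz. $$
Letting $R\to\infty$ gives $\kappa\ge\frac4{k-2}$.

\medskip
\textbf{$\bullet$ Proof of (b).} For small $\eta>0$, let $f$ be the characteristic function of
$$ \big\{r\omega:\ \omega\in S^2,\ |\omega_1|>\eta,\ 0<r<|\omega_1|^{-\frac12}\big\}. $$
Then $\Lambda f(0)=\pi\log\frac1\eta$. At $v=0$, the function in \eqref{eq:funk} is $G(\omega)=\frac1{2|\omega_1|}\ind_{|\omega_1|>\eta}$. Suppose that $|\omega_1|\le\frac12$. On the great circle orthogonal to $\omega$, the first coordinate is $(1-\omega_1^2)^{1/2}\cos\vartheta$, so $\mathcal{F}G(\omega)\gtrsim\log\frac1\eta$. Hence $Q^+(f,f)(0)\gtrsim\log^2\frac1\eta$, and we let $\eta\to0$.

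\medskip
\textbf{$\bullet$ Proof of (c).} Take $f=\ind_{|\cdot|\le\eta}$ and $v=0$. If $|v_*|\le\eta$, then $|v'|,|v'_*|\le\eta$. Therefore
$$ Q^+(f,f)(0)\ge Lf(0)=c_\gamma\eta^{3+\gamma},\qquad\Lambda_\epsilon f(0)\lesssim\eta^4,\qquad\|f\|_k=\jb{\eta}^k. $$
As $\eta\to0$, the estimate \eqref{eq:gain} forces $\kappa\ge1$.
\end{proof}

\end{document}
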